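\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,bbm}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\uHom}{\underline{Hom}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\Sing}{SS}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\kos}{kos}
\DeclareMathOperator{\spec}{Spec}
\newcommand{\tCC}{\widetilde{\CC}}
\newcommand{\tCH}{\widetilde{\mathrm{CH}}}
\newcommand{\un}{\mathbbm 1}
\newcommand{\pur}{\mathfrak p}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\renewcommand{\AA}{\mathbb A}
\newcommand{\GG}{\mathbb G_m}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}

\newtheorem{thm}{Theorem}[section]
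\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{num}[thm]{}
\numberwithin{equation}{thm}

\title{Purity and quadratic characteristic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the singular support and the characteristic cycle of a constructible motivic spectrum on a smooth quasi-projective variety over a perfect field, with the exponential characteristic inverted.
The singular support is the exact obstruction to purity.
The characteristic cycle is a Chow--Witt cycle on the cotangent bundle. It commutes with all proper direct images, satisfies an index formula in the Grothendieck--Witt ring, and has Saito's cycle as its rank.
\end{abstract}

\maketitle
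\tableofcontents

\subsection*{Introduction}

\emph{Absolute purity} computes $h^!$ of the unit object, for a morphism $h$ between regular schemes. For the rational motivic sphere it was established in \cite{DFJK19, DFJK21}. For general coefficients $E$, the purity map
$$
\pur_h:h^*E\otimes h^!\un\longrightarrow h^!E
$$
is usually not invertible, even if $h$ is a morphism of smooth varieties.

In sheaf theory this failure is governed by two invariants on the cotangent bundle. The \emph{singular support} tells where purity fails. The \emph{characteristic cycle} tells by how much, and computes Euler characteristics through an index formula. On manifolds they are due to Kashiwara and Schapira \cite{Kas85, KS90}. For \'etale sheaves, where the theory contains that of wild ramification, they are due to Beilinson \cite{Bei16} and Saito \cite{Sai17}. Saito's conjecture on proper direct images was proved up to $p$-torsion by Abe \cite{Abe22}, and the \'etale theory has recently been rebuilt on microlocalization \cite{Sai26, SXY26}.

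Cisinski proposed, as is recorded in \cite{SXY26}, to develop such a theory for motives. The Euler characteristic of a motivic spectrum is a virtual quadratic form, so the multiplicities should be quadratic forms too. Parts of this picture are known. Preis introduced a weak singular support for \'etale motives \cite{Pre23}. Jin and Yang constructed characteristic classes on the variety itself \cite{JY21}, and proved a quadratic Grothendieck--Ogg--Shafarevich formula after inverting $2$ or in odd dimension \cite{JY22}. The methods used for \'etale sheaves rely on perverse sheaves, on numerical Swan conductors or on the Artin--Schreier sheaf, none of which is available in $\SH$.

\bigskip

In this paper we construct both invariants. Let $k$ be a perfect field of exponential characteristic $p$, let $X$ be a smooth quasi-projective $k$-scheme of dimension $n$, and let $E$ be a constructible object of $\SH(X)[1/p]$. We define a closed conical subset $\Sing(E)\subset T^*X$ of dimension at most $n$. It is the smallest such subset, lying over the whole support of $E$, for which $\pur_h$ is invertible whenever $h$ is non-characteristic (Theorems \ref{thm:SS} and \ref{thm:holonomic}). We then define a class $\CC(E)$ in the twisted stable cohomotopy of $T^*X$ with support in $\Sing(E)$ (Theorem \ref{thm:CC}), and hence a Chow--Witt cycle
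$$
\tCC(E)=\sum_a m_a\,[C_a]\ \in\ \tCH{}^n_{\Sing(E)}(T^*X,\det T_X)[1/p].
$$
Here $C_a$ runs over the $n$-dimensional components of $\Sing(E)$, and $m_a$ is a twisted virtual quadratic form over $k(C_a)$. The class is additive in $E$, and $\tCC(\un_X)$ is $(-1)^n$ times the zero section (Proposition \ref{prop:basic}). For every proper morphism $f$, with no assumption on dimensions or separability,
$$
\CC(f_*E)=f_!\CC(E)
$$
(Theorem \ref{thm:push}). In particular, for $X$ projective we obtain the \emph{quadratic index formula}
$$
\chi(X,E)=\big(\tCC(E),\,T^*_XX\big)\quad\text{in }\GW(k)[1/p].
$$
The ranks of the $m_a$ are Saito's multiplicities for the $\ell$-adic realization of $E$ (Theorem \ref{thm:saito}), so the $m_a$ see wild ramification. As an application, we prove for quasi-projective varieties the case of the quadratic Grothendieck--Ogg--Shafarevich formula that Jin and Yang left as a conjecture (Corollary \ref{cor:GOS}). The constructions and the direct image formula also hold integrally over an arbitrary base, for universally locally acyclic objects.

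One feature of the classical theory does not survive: the singular support of a Voevodsky motive can have a component of dimension less than $n$ (Example \ref{ex:small}). We do not treat external products, nor inverse images of $\CC$ by morphisms that are not \'etale. Over an arithmetic base our theory is relative, so it does not address absolute purity in mixed characteristic.

The main new ingredient is a simple modification of the trace. The characteristic class of $E$ is a composite $\Delta_*\un\to DE\boxtimes E\to\Delta_*K_X$ on $X\times X$. If $F$ is a function vanishing on the diagonal, we tensor the middle term with $F^*j_*\un$, where $j:\GG\to\AA^1$. The composite does not change, but it now factors through an object supported where $dF$ meets $\Sing(E)$. The functions $F$ with given differential form an affine space, so these localized classes descend to $T^*X$.

Defining the cycle as a microlocalized trace goes back to \cite{KS90}. Our class for a single function is a variant of the localized class of Abbes--Saito \cite{AS07} and of the non-acyclicity class of Yang--Zhao \cite{YZ25}, whose motivic form appears in \cite{JY22}. Homotopy invariance in the space of test functions is exploited, for a different construction, in \cite{Abe22}. Our treatment of the singular support is a local version of Beilinson's argument by the Radon transform (see also \cite{HY18}). The comparison with Saito's cycle proceeds by reduction to curves, as in \cite{SY17, Sai26}.

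\subsection*{Organization of the paper}
Section 1 collects the facts on local acyclicity that we need. Section 2 is devoted to the singular support, and Section 3 to the characteristic cycle and its direct images. In Section 4 we pass to Chow--Witt groups and give the applications.

\subsection*{Conventions}
Schemes are noetherian of finite dimension. Morphisms are separated of finite type, except for extensions of a base field. We fix a base scheme $S$, over which products and cotangent bundles are taken. We also fix a subring $\Lambda\subset\QQ$ and write $\SH$ for the $\Lambda$-linear stable motivic homotopy $\infty$-category. We speak of the \emph{geometric case} when $S=\spec k$ with $k$ perfect of exponential characteristic $p$, and $\Lambda=\ZZ[1/p]$. Statements not restricted to that case use only the six operations \cite{Ayo07, CD19}, and hold in any motivic $\infty$-category.

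For $a:X\to S$ smooth we put $K_X=a^!\un=\Th(T_X)$. This identification is normalized as in \cite{DJK21}: for a section $s$, the isomorphism $s^!a^!=\mathrm{id}$ comes from the canonical isomorphism between $s^*T_X$ and the normal bundle of $s$. An object is \emph{supported} on a closed subset if it vanishes on the complement, and $\supp(E)$ is the smallest such subset. For a closed immersion $i:\Sigma\to B$ we put $\Gamma_\Sigma=i_*i^!$ and $H^0_\Sigma(B,M)=\Hom(\un_B,\Gamma_\Sigma M)$. Obvious inverse images are omitted or indicated by a subscript.

\section{Basics on local acyclicity}

\begin{df}\label{df:acyclic}
Let $f:U\to Y$ be a morphism, $A\in\SH(U)$ and $D_fA=\uHom(A,f^!\un)$. We say that $A$ is \emph{acyclic over $Y$} if for every $Y$-scheme $W$ and every $A'\in\SH(W)$ the canonical map
\begin{equation}\label{eq:ula}
p_1^*D_fA\otimes p_2^*A'\longrightarrow\uHom(p_1^*A,p_2^!A')
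\end{equation}
is an isomorphism on $U\times_YW$.
\end{df}

This is universal local acyclicity in the form given by Lu and Zheng: $(U,A)$ is dualizable in the category of cohomological correspondences over $Y$. It is enough to test \eqref{eq:ula} on $(W,A')=(U,A)$. We use the following formal properties, for which see \cite[\S2]{LZ22}, \cite[\S\S4.4--4.5]{HM24} and, for motives, \cite{JY21, Pre23, FK24}.
\begin{itemize}
\item[(LA1)] Acyclic objects form a thick subcategory, stable under tensor product with dualizable objects. If $f$ is smooth, $\un_U$ is acyclic. If $f$ is the identity, acyclic means dualizable.
\item[(LA2)] Acyclicity is stable under base change. If $A$ is acyclic, then $D_fA$ is acyclic and commutes with base change, and $D_fD_fA=A$.
\item[(LA3)] Acyclicity is preserved by smooth inverse images and proper direct images of $Y$-schemes. It can be checked on a Nisnevich cover of $U$, or after direct image by a closed immersion.
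\item[(LA4)] If $A$ is acyclic over $Y$ and $M\in\SH(Y)$ is acyclic over $Y'$, then $A\otimes f^*M$ is acyclic over $Y'$.
\item[(LA5)] If $A$ is acyclic, then $A\otimes f^*M=\uHom(D_fA,f^!M)$ for all $M$. So if $i$ is a closed immersion into $Y$ with $i^!M=0$, then $i_U^!(A\otimes f^*M)=0$.
\end{itemize}

\begin{num}\label{num:kernel}
Let $E\in\SH(X)$ be acyclic over $S$, with dual $DE$, and let $K_X$ be the exceptional inverse image of $\un_S$. The \emph{kernel} of $E$ is $\cK_E=DE\boxtimes E$. For $E'\in\SH(X)$, \eqref{eq:ula} gives $\Delta^!(DE\boxtimes E')=\uHom(E,E')$. The identity of $E$ and the evaluation $DE\otimes E\to K_X$ thus define maps
$$
\Delta_*\un\xrightarrow{\ \mathrm{coev}\ }\cK_E\xrightarrow{\ \mathrm{ev}\ }\Delta_*K_X .
$$
Their composite is the \emph{characteristic class} $C_X(E)\in H^0(X,K_X)$. These maps are compatible with base change and with \'etale inverse images. We also need their compatibility with proper maps, which underlies the Lefschetz--Verdier formula (\cite[\S2]{LZ22}, \cite[\S3]{JY21}).
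\begin{itemize}
\item[(LA6)] If $f:X\to X'$ is proper, then $\cK_{f_*E}=(f\times f)_*\cK_E$. The maps $\mathrm{coev}$ and $\mathrm{ev}$ of $f_*E$ are the direct images of those of $E$, composed with $\un\to f_*\un$ and $f_*K_X\to K_{X'}$.
\end{itemize}
\end{num}

\begin{num}\label{num:generators}
Over a field of exponential characteristic $p$, with $\Lambda=\ZZ[1/p]$, we use two results of Elmanto and Khan \cite[Thm.~2.1.1, Prop.~3.1.3]{EK20}, the second of which extends a theorem of Bondarko and D\'eglise \cite{BD17}. First, universal homeomorphisms induce equivalences on $\SH$. Second, the constructible objects on a scheme $U$ of finite type form the thick subcategory generated by the $w_*\un(m)$, where $w:W\to U$ is proper and $W$ is smooth over a finite purely inseparable extension of the field.
\end{num}

The following consequence is known (compare \cite{Pre23}).

\begin{prop}\label{prop:generic}
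In the geometric case, let $U\to Y$ be a morphism with $Y$ integral, and let $A\in\SH(U)$ be constructible. Then $A$ is acyclic over a dense open subset of $Y$. In particular, constructible objects are acyclic over $k$.
\end{prop}
\begin{proof}
Apply \ref{num:generators} to the generic fibre. By continuity and (LA1), after shrinking $Y$ we may assume $A=w_*\un$, where $w:W\to U$ is proper and $W$ is smooth over a scheme $Y'$ which is finite, radicial and surjective over $Y$. By topological invariance, the map \eqref{eq:ula} for $\un_{Y'}$ over $Y$ is identified with the one for $\un_Y$. So $\un_{Y'}$ is acyclic over $Y$, and we conclude by (LA4) and (LA3).
\end{proof}

\section{Singular support and purity}

From now on $X$ is smooth over $S$ of relative dimension $n$, with cotangent bundle $\pi:T^*X\to X$, and $E\in\SH(X)$ is acyclic over $S$.

\begin{df}\label{df:micro}
Let $C\subset T^*X$ be a closed conical subset. A \emph{family} is a pair of morphisms $X\xleftarrow{h}U\xrightarrow{g}Y$ with $g$ smooth. It is \emph{non-characteristic} at a geometric point $u$ of $U$ if the map $T^*_{h(u)}X\to T^*_u(U/Y)$ kills no nonzero covector of $C$. This is an open condition on $u$. A morphism $h$ with smooth source is non-characteristic if the corresponding family with $Y=S$ is.

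We say that $E$ is \emph{micro-supported} on $C$ if it is supported on $\pi(C)$, and $h^*E$ is acyclic over $Y$ for every non-characteristic family.
\end{df}

The objects micro-supported on $C$ form a thick subcategory, and the condition is Zariski local on $X$. The next lemma reduces everything to families of hypersurfaces.

\begin{lm}\label{lm:key}
Let $(h,g)$ be a family. Let $N\subset U\times X$ be an open neighbourhood of the graph $\Gamma$ of $h$, and let $\varphi_1,\dots,\varphi_n$ be functions on $N$ generating the ideal of $\Gamma$. Let $I\subset N\times\PP^{n-1}$ be defined by $\sum a_i\varphi_i=0$. Assume that one of the following holds at each point $(u,[a])$ of $\Gamma\times\PP^{n-1}\subset I$:
\begin{enumerate}
\item[(a)] the differential of $\sum a_i\varphi_i$ along $X$ has nonzero image in $T^*_u(U/Y)$;
\item[(b)] $E_I$ is acyclic over $U\times\PP^{n-1}$ near that point.
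\end{enumerate}
Then $h^*E$ is acyclic over $Y$.
\end{lm}
\begin{proof}
We first check that $E_I$ is acyclic over $Y$ near each such point. In case (b) this follows from (LA4). In case (a), differentiating $\varphi_i(u,h(u))=0$ shows that $\sum a_i\varphi_i$ has nonzero differential along $U/Y$. So $I\to Y\times X$ is smooth at the point, and we apply (LA2) and (LA3). As $I\to N$ is proper, we may shrink $N$ and assume that $E_I$ is acyclic over $Y$ everywhere.

Let $q:N\times\PP^{n-1}\to N$ be the projection and $j$ the inclusion of the complement of $I$. The object $E_N$ is acyclic over $Y$, because $N\to Y\times X$ is smooth. Hence so is $M=q^!E_N=q^*E_N\otimes\Th(T_q)$. So is $M_I$, by the first step. By localization, $j_!j^*M$ is acyclic over $Y$, and therefore so is
$$
q_!j_!j^*M=(qj)_!(qj)^!E_N .
$$
Now $qj$ is an affine bundle over $N-\Gamma$. The displayed object is thus the extension by zero of $E_{N-\Gamma}$. The cone of its map to $E_N$ is the direct image of $h^*E$ by the closed immersion $U=\Gamma\to N$. We conclude by (LA1) and (LA3).
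\end{proof}

\begin{num}\label{num:hyperplanes}
Suppose that $X$ has \'etale coordinates $t:X\to\AA^n$. Identify $P=X\times\PP^{n-1}$ with the bundle of lines in $T^*X$, the point $(x,[a])$ being spanned by $\sum a_i\,dt_i$. Let $Y_0$ be the scheme of affine hyperplanes in $\AA^n$. Sending $(x,[a])$ to the hyperplane through $t(x)$ with direction $[a]$ defines a family
$$
X\xleftarrow{h_0}P\xrightarrow{g_0}Y_0 .
$$
At $(x,[a])$, the kernel of $T^*X\to T^*(P/Y_0)$ is the line of $\sum a_i\,dt_i$. So this family is non-characteristic for $C$ exactly outside $\PP(C)$. Let $\Sigma_E\subset P$ be the complement of the largest open subset on which $h_0^*E$ is acyclic over $Y_0$.
\end{num}

\begin{thm}\label{thm:SS}
There is a smallest closed conical subset $\Sing(E)\subset T^*X$ on which $E$ is micro-supported. In \'etale coordinates, it is the union of the cone over $\Sigma_E$ and of the zero section over $\supp(E)$.
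\end{thm}
\begin{proof}
Assume first that $X$ has \'etale coordinates, and let $C_E$ be this union. By \ref{num:hyperplanes}, it is contained in every $C$ on which $E$ is micro-supported.

Conversely, let $(h,g)$ be non-characteristic for $C_E$. The functions $\varphi_i(u,x)=t_i(x)-t_i(h(u))$ generate the ideal of the graph in a neighbourhood $N$. The scheme $I$ of Lemma \ref{lm:key} is then open in a base change of $g_0$. If $(h(u),[a])\notin\Sigma_E$, then (b) holds by (LA2). Otherwise (a) holds by the assumption on the family. So $E$ is micro-supported on $C_E$.

The formation of $C_E$ commutes with restriction to open subsets, and by minimality it does not depend on the coordinates. The general case follows by gluing.
\end{proof}

For $f:X\to X'$ a morphism of smooth $S$-schemes, consider the correspondence
\begin{equation}\label{eq:corr}
T^*X\xleftarrow{\ df\ }X\times_{X'}T^*X'\xrightarrow{\ f'\ }T^*X' .
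\end{equation}
If $f$ is proper, put $f_\circ C=f'(df^{-1}C)$. If $f$ is non-characteristic for $C'\subset T^*X'$, put $f^\circ C'=df(f'^{-1}C')$. Both are closed conical subsets.

\begin{prop}\label{prop:SS}
\begin{enumerate}
\item $E$ is dualizable if and only if $\Sing(E)$ lies in the zero section. Moreover $\Sing(DE)=\Sing(E)$.
\item If $f:X\to X'$ is proper, then $\Sing(f_*E)\subset f_\circ\Sing(E)$.
\item If $h:Z\to X$ is non-characteristic for $\Sing(E)$, then $\Sing(h^*E)\subset h^\circ\Sing(E)$, and $\pur_h:h^*E\otimes h^!\un\to h^!E$ is an isomorphism.
\end{enumerate}
\end{prop}
\begin{proof}
(1) For the first assertion, use (LA1) and the family $(\mathrm{id},\mathrm{id})$. For the second, $D_{g_0}(h_0^*E)$ is $h_0^*DE$ up to an invertible factor, so $\Sigma_{DE}=\Sigma_E$ by (LA2).

(2) Take coordinates $t$ on $X'$, with hyperplane family $P'\to Y_0$. Consider a point $(x,[a])$ of $X\times_{X'}P'$ at which $\xi=df(\sum a_i\,dt_i)$ is not in $\Sing(E)$. Either $E$ vanishes near $x$, or $\xi\neq0$. In the latter case $X\leftarrow X\times_{X'}P'\to Y_0$ is a non-characteristic family near that point. In both cases $E$ is acyclic over $Y_0$ there. By proper base change and (LA3), $\Sigma_{f_*E}\subset\PP(f_\circ\Sing(E))$. Finally $\supp(f_*E)\subset f(\supp E)$.

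(3) A non-characteristic family for $h^\circ\Sing(E)$, composed with $h$, is non-characteristic for $\Sing(E)$. This gives the inclusion.

Purity holds for the smooth projection $Z\times X\to X$, so it remains to treat the graph $\gamma:Z\to Z\times X$. Locally, it is the fibre at $0$ of a smooth morphism $\varphi:N\to\AA^n$, with $N$ open in $Z\times X$. The family $X\leftarrow N\to\AA^n$ is non-characteristic along $Z$, so we may assume $E_N$ acyclic over $\AA^n$. Let $j$ be the complement of the origin, and tensor $E_N$ with the inverse image of the triangle $0_*0^!\un\to\un\to j_*\un$. By (LA5), $\gamma^!$ kills the third term. So the canonical map $h^*E\otimes(0^!\un)_Z\to\gamma^!E_N$ is invertible. The same holds for $E=\un$, and the claim follows.
\end{proof}

\begin{thm}\label{thm:holonomic}
In the geometric case, let $E\in\SH(X)$ be constructible.
\begin{enumerate}
\item One has $\dim\Sing(E)\leq n$. In characteristic zero, $\Sing(E)$ is contained in a finite union of conormal varieties.
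\item $\Sing(E)$ is the smallest closed conical subset $C$ such that $E$ is supported on $\pi(C)$ and $\pur_h$ is invertible on $E$ for every morphism $h:Z\to X$, with $Z$ smooth, which is non-characteristic for $C$.
\end{enumerate}
\end{thm}
\begin{proof}
We may assume that $X$ is closed in an affine space whose first $n$ coordinates $t_i$ are \'etale coordinates on $X$.

(1) Let $V$ be the affine space of polynomials of degree at most $3$. These separate $1$-jets at any two distinct geometric points of $X$. By Proposition \ref{prop:generic}, there is a dense open cone $V^\circ\subset V$ over which the inverse image of $E$ to the universal hypersurface $\{(x,f):f(x)=0\}$ is acyclic.

Suppose that $\Sing(E)$ has a component $C$ of dimension $n+1+e$, with $e\geq0$. Put
$$
R=\{(x,\xi,f)\in C\times V:\ f(x)=0,\ df(x)=\xi\}.
$$
It is an affine bundle over $C$, of total dimension $\dim V+e$. By separation of jets, $\dim(R\times_VR)\leq\dim V+2e$. If the image of $R$ in $V$ has codimension $c$, then $\dim(R\times_VR)\geq\dim V+2e+c$. Hence $R\to V$ is dominant.

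Let $\eta\in\Sigma_E$ be the generic point of $\PP(C)$. We may assume that it lies in the chart $a_1=1$ of $P$. For $u=(x,[a])$ in this chart, put $\xi(u)=\sum a_i\,dt_i$. The polynomials $f$ with $f(x)=0$ and $df(x)=\xi(u)$ form an affine bundle over the chart. Its fibre at $\eta$ meets $V^\circ$, by dominance and because $V^\circ$ is a cone. The residue field of $\eta$ is infinite. So this bundle has a section $u\mapsto f_u$ with values in $V^\circ$ over an open neighbourhood $U$ of $\eta$.

Apply Lemma \ref{lm:key} to the restriction of $(h_0,g_0)$ to $U$, with
$$
\varphi_1(u,x')=f_u(x'),\qquad \varphi_i(u,x')=t_i(x')-t_i(h_0(u))\quad(i\geq2).
$$
Condition (a) holds except at $[1:0:\dots:0]$. Near that point, the hypersurfaces of the lemma are defined by polynomials in $V^\circ$, so (b) holds. Thus $\eta\notin\Sigma_E$, a contradiction.

In characteristic zero, \ref{num:generators} and Proposition \ref{prop:SS}(2) reduce the last assertion to the sets $w_\circ(T^*_WW)$. By generic smoothness, $W$ has a finite partition into locally closed subsets, each smooth over a smooth subvariety of $X$. The conormal varieties of these subvarieties cover $w_\circ(T^*_WW)$.

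(2) By Proposition \ref{prop:SS}(3), $\Sing(E)$ has the stated property. Let $C$ be another such subset. Put $U=P-\PP(C)$ and $A=(h_0^*E)_U$. We must show that $A$ is acyclic over $Y_0$. By (LA2) it suffices to do so for its dual $DA$ over $k$, which is constructible by \ref{num:generators}.

Both sides of \eqref{eq:ula} commute with proper direct images in $A'$. By \ref{num:generators}, it is therefore enough to test \eqref{eq:ula} for $DA$ on $A'=\un_W$, with $W$ smooth over $k$. Let $v:U\times_{Y_0}W\to U$ be the projection, a morphism of smooth $k$-schemes. The map to be tested is
$$
v^*\uHom(DA,g_0^!\un)\longrightarrow\uHom(v^*DA,v^*g_0^!\un).
$$
Up to invertible factors, this is $\pur_v$ on $DDA=A$. The composite $h_0v$ is non-characteristic for $C$, since its restrictions to the fibres over $W$ are. So $\pur_{h_0v}$ is invertible on $E$. As $h_0$ is smooth, $\pur_v$ is invertible on $A$.
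\end{proof}

For \'etale sheaves every component of the singular support has dimension exactly $n$ \cite{Bei16}. This fails for motives.

\begin{ex}\label{ex:small}
We work with Voevodsky motives with coefficients in $\FF_2$, over $\QQ$-schemes \cite{CD15}. For an \'etale double cover $Y'\to Y$, let $\kos(Y'/Y)$ be the complex of sheaves with transfers $\FF_2(Y)\to\FF_2(Y')\to\FF_2(Y)$. It is a dualizable motive, which vanishes if the cover splits.

Let $M$ be the motive on $\PP^1_\QQ$ obtained as follows: take $\kos$ of the cover $w^2=u^2-2$ away from its branch point, extend by zero, and tensor with $\kos(\QQ(\sqrt2)/\QQ)$. Then $M$ vanishes on Nisnevich neighbourhoods of the branch point and of $\infty$. In particular it is dualizable. Its fibre at $0$ is
$$
M_0=\kos(\QQ(\sqrt{-2})/\QQ)\otimes\kos(\QQ(\sqrt2)/\QQ).
$$
This is a complex of homotopy invariant sheaves. On sections over $\QQ$, its last differential is zero and has target $\FF_2$. Hence $M_0\neq0$.

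Let $\sigma:\widetilde X\to\AA^2$ be the blow-up of the ideal $(y,x^2)$, let $u=y/x^2:\widetilde X\to\PP^1$, and put $E=\sigma_*u^*M$. Away from the origin $E$ is dualizable. Consider the family of lines $x+cy=b$. On the chart $u\neq\infty$ it pulls back to
$$
(x,u,c)\longmapsto(x+cux^2,\,c),
$$
which is smooth. Along $u=\infty$, the object $u^*M$ vanishes Nisnevich locally. By (LA3), $\Sigma_E$ contains no point other than $(0,[dy])$.

Suppose that $E$ is dualizable. Its restriction to the line $x=0$ is supported at the origin $i$. So the map $i^!\to i^*$ is invertible on it. By purity this map is also multiplication by the Euler class of a trivial line bundle, so the fibre $E_0$ vanishes. The restriction of $E$ to the line $y=0$ is then the extension by zero of the constant motive $M_0$. Its $i^!$ is $M_0[-1]\oplus M_0(-1)[-2]\neq0$, whereas purity forces it to vanish. So $E$ is not dualizable, and the line spanned by $dy$ in $T_0^*\AA^2$ is a one-dimensional component of $\Sing(E)$.
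\end{ex}

\section{The characteristic cycle}

In this section all smooth $S$-schemes $X$, $X'$ are locally closed in some $\PP^m_S$, and $C\subset T^*X$ is a closed conical subset on which $E$ is micro-supported.

\begin{num}\label{num:J}
Put $\cJ=j_*\un$, where $j:\GG\to\AA^1$. It sits in the triangle $0_*\un(-1)[-2]\to\un\to\cJ$. This has two consequences.

First, for every $S$-scheme $B$ and every $M\in\SH(B)$, relative purity for the zero section of $\AA^1_B$ gives
\begin{equation}\label{eq:J}
0^!(M\boxtimes\cJ)=0 .
\end{equation}
Second, if $a:\AA^1\to S$ is the projection, the restriction map $a_*\cJ\to0^*\cJ$ is invertible, because this is true for the other two terms of the triangle. Restriction to the section $1$ then defines
$$
r:0^*\cJ\xleftarrow{\ \sim\ }a_*\cJ\longrightarrow1^*\cJ=\un_S ,
$$
which is a retraction of the unit $\un_S\to0^*\cJ$.
\end{num}

\begin{num}\label{num:supports}
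We will repeatedly use the following remark. Let $\un_B\to A\to M$ be maps in $\SH(B)$, with $A$ supported on a closed subset $\Sigma$. The second map lifts uniquely to $\Gamma_\Sigma M$, so we get a class in $H^0_\Sigma(B,M)$. By uniqueness, two such factorizations give the same class as soon as there is a map $A\to A'$ under $\un_B$ and over $M$ in the homotopy category. For the same reason, the class is compatible with inverse images and with enlarging $\Sigma$.
\end{num}

\begin{df}
A \emph{test function} on $X$ consists of a morphism $b:B\to X$, an open neighbourhood $N\subset B\times X$ of its graph $\delta:B\to N$, and a function $F:N\to\AA^1$ with $F\delta=0$. Its differential along $X$ is a morphism $dF:B\to T^*X$ lifting $b$. We put $\Sigma_F=dF^{-1}(C)$.
\end{df}

\begin{lm}\label{lm:vanish}
For every $M\in\SH(B)$, the object $\delta^!\big((M\boxtimes E)_N\otimes F^*\cJ\big)$ is supported on $\Sigma_F$.
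\end{lm}
\begin{proof}
Let $\beta\notin\Sigma_F$. If $b(\beta)\notin\pi(C)$, then $E$ vanishes near $b(\beta)$. Otherwise $dF(\beta)\neq0$, so $g=(\mathrm{pr}_B,F):N\to B\times\AA^1$ is smooth near $\delta(\beta)$. The kernel of $T^*X\to T^*(N/B\times\AA^1)$ at this point is the line of $dF(\beta)$. Hence $(\mathrm{pr}_X,g)$ is a non-characteristic family near $\delta(\beta)$, and $E_N$ is acyclic over $B\times\AA^1$ there. Our object is $\delta^!(E_N\otimes g^*(M\boxtimes\cJ))$, and $\delta$ factors through $F^{-1}(0)$. We conclude by (LA5) and \eqref{eq:J}.
\end{proof}

\begin{num}\label{num:cF}
Pulling back \ref{num:kernel} along $b\times\mathrm{id}$ gives maps $\delta_*\un\to(\cK_E)_N\to\delta_*b^*K_X$. Put
$$
\cK_{E,F}=(\cK_E)_N\otimes F^*\cJ .
$$
Since $F\delta=0$, the unit of $\cJ$ and the retraction $r$ give maps
$$
\delta_*\un\longrightarrow\cK_{E,F}\longrightarrow\delta_*(b^*K_X\otimes0^*\cJ)\xrightarrow{\ r\ }\delta_*b^*K_X .
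$$
Applying $\delta^!$, we obtain a factorization $\un_B\to\delta^!\cK_{E,F}\to b^*K_X$ of $b^*C_X(E)$. By Lemma \ref{lm:vanish} and \ref{num:supports}, it defines a class
$$
c_F(E)\in H^0_{\Sigma_F}(B,K_X).
$$
This class does not change when $N$ is shrunk. It commutes with inverse image along any $v:B'\to B$: apply \ref{num:supports} to the exchange map $v^*\delta^!\to\delta'^!v^*$.
\end{num}

\begin{thm}\label{thm:CC}
There is a unique class
$$
\CC(E)\in H^0_C(T^*X,K_X)
$$
such that $dF^*\CC(E)=c_F(E)$ for every test function $F$. Its inverse image by the zero section is $C_X(E)$ once supports are forgotten.
\end{thm}
\begin{proof}
We first show that $c_F(E)$ depends only on $dF$. If $dF=dF'$, then $\tau F+(1-\tau)F'$ is a test function parametrized by $B\times\AA^1$. Its class lies in $H^0_{\Sigma_F\times\AA^1}(B\times\AA^1,K_X)$, and restricts to $c_{F'}(E)$ and $c_F(E)$ at $\tau=0$ and $\tau=1$. These are equal by homotopy invariance.

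Next we construct a test function $F_0$ for which $dF_0:B_0\to T^*X$ is a composite of affine bundles. Embed $X$ in $\PP^m$. A point $x$ is a line $L_x$ in the trivial bundle $\mathcal V$ of rank $m+1$. Let $B_0$ parametrize triples $(x,\lambda,\mu)$, where $\lambda,\mu:\mathcal V\to L_x$ are linear, $\lambda$ is the identity on $L_x$ and $\mu$ vanishes on $L_x$. On the open subset $\{\lambda(x')\neq0\}$ of $B_0\times X$, put $F_0=\mu(x')/\lambda(x')$. Then $dF_0$ is the composite of the affine bundle $B_0\to T^*\PP^m|_X$ which forgets $\lambda$, and of the surjection $T^*\PP^m|_X\to T^*X$.

By homotopy invariance there is a unique class $\CC(E)$ with $dF_0^*\CC(E)=c_{F_0}(E)$. Let $F$ be any test function. On $B\times_{T^*X}B_0$ the inverse images of $F$ and $F_0$ have the same differential, hence the same class. The projection to $B$ is a composite of affine bundles, so $dF^*\CC(E)=c_F(E)$. The last assertion is the case $B=X$, $F=0$.
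\end{proof}

\begin{df}
We call $\CC(E)$ the \emph{characteristic cycle} of $E$. It is compatible with enlarging $C$, so the finest version is obtained for $C=\Sing(E)$.
\end{df}

\begin{prop}\label{prop:basic}
\begin{enumerate}
\item If $E'\to E\to E''$ is a cofibre sequence of objects micro-supported on $C$, then $\CC(E)=\CC(E')+\CC(E'')$.
\item $\CC$ commutes with base change in $S$ and with \'etale inverse images.
\item If $M\in\SH(X)$ is dualizable, with Euler characteristic $\chi(M)\in\End(\un_X)$, then $\CC(M\otimes E)=\chi(M)\cdot\CC(E)$.
\item The class $\CC(\un_X)\in H^0_X(T^*X,K_X)=\Hom(\Th(T^*X),\Th(T_X))$ is an isomorphism. In the dual bases given by \'etale coordinates it equals $(-1)^n$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $\mathcal C$ be the small stable subcategory generated by the three objects, and fix a test function. For $E_1,E_2\in\mathcal C$, the construction of \ref{num:cF} gives maps of spectra
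$$
\mathrm{map}(E_1,E_2)\to\Gamma\big(B,\delta^!((DE_1\boxtimes E_2)_N\otimes F^*\cJ)\big)\to\Gamma\big(B,\Gamma_{\Sigma_F}b^*(DE_1\otimes E_2)\big).
$$
The second one uses $r$ and Lemma \ref{lm:vanish}. Both are natural transformations of bi-exact functors on $\mathcal C^{op}\times\mathcal C$. The evaluations define a map from the coend of $DE_1\otimes E_2$ to $K_X$. Taking coends, we therefore get
$$
\mathrm{THH}(\mathcal C)\longrightarrow\Gamma(B,\Gamma_{\Sigma_F}b^*K_X),
$$
sending the class of $\mathrm{id}_E$ to $c_F(E)$. The class of $\mathrm{id}_E$ is the image of $[E]$ under the Dennis trace $K_0(\mathcal C)\to\pi_0\mathrm{THH}(\mathcal C)$, so it is additive (see \cite{HSS17}).

(2) A family or a test function on $X_{S'}$ is also one on $X$, and the kernels correspond by (LA2). Now let $X'\to X$ be \'etale, and let $F$ be a test function on $X$ whose morphism $b$ is lifted to $X'$. It induces a test function on $X'$, defined on an \'etale neighbourhood of $\delta(B)$ in $N$. This changes neither $\delta^!\cK_{E,F}$ nor its two structural maps. Apply this to the inverse image of $F_0$ to $B_0\times_XX'$.

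(3) We have $\cK_{M\otimes E}=(M^\vee\boxtimes M)\otimes\cK_E$, and $\delta^!$ commutes with tensor product by dualizable objects. So the factorization of \ref{num:cF} for $M\otimes E$ is the tensor product of the one for $E$ with $\un\to M^\vee\otimes M\to\un$.

(4) By (2) we may assume $X=V=\AA^n$, and by homotopy invariance we may compute over the origin. So we take $B=V^\vee$, $b=0$, $N=B\times V$ and $F(\xi,v)=\langle\xi,v\rangle$. The kernel is the constant object $\Th(V)$, the map $\mathrm{ev}$ is restriction to $\delta(B)$, and $\mathrm{coev}$ is the purity isomorphism of $\delta$. In the kernel, $K_X$ comes from the first factor of $X\times X$, whereas $v$ is a coordinate on the second. Hence this isomorphism identifies the normal bundle $V$ with $T_0X$ by $-1$, which contributes a factor $\langle-1\rangle^n$. Removing $\Th(V)$, it remains to compute
\begin{equation}\label{eq:norm}
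\delta^!\un\longrightarrow\delta^!F^*\cJ\longrightarrow\Gamma_0\un_B .
\end{equation}

Let $Q=F^{-1}(1)$, and write $q$ for the projections of $N$ and of its subschemes to $B$. Since $Q$ is an affine bundle over $B-0$, we have $\Gamma_0\un=\fib(\un\to q_*\un_Q)$. Consider the maps
$$
\alpha:q_*F^*\cJ\to\delta^*F^*\cJ\xrightarrow{r}\un_B,\qquad\beta:q_*F^*\cJ\to q_*\un_Q ,
$$
both given by restriction. The composite of $\alpha$ with $\un\to q_*\un_Q$ is $\beta$. Indeed, pull back along $\AA^1\times Q\to N$, $(t,\xi,v)\mapsto(\xi,tv)$. Then $F$ becomes $t$, and the equality is the definition of $r$.

So $\alpha$ lifts to a map $\fib(\beta)\to\Gamma_0\un$. As $Q$ does not meet $\delta(B)$, the map $\delta^!F^*\cJ\to q_*F^*\cJ$ factors canonically through $\fib(\beta)$. By uniqueness, the composite of these two maps is the second arrow of \eqref{eq:norm}. Since $\alpha$ is the identity on $q_*\un=\un$, the map \eqref{eq:norm} is the restriction
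$$
\fib(\un\to q_*\un_{N-\delta(B)})\longrightarrow\fib(\un\to q_*\un_Q).
$$
In other words, it corresponds to the suspension of the equivalence $V^\vee-0\leftarrow Q\to V-0$.

To find the degree of this equivalence, consider the maps $w:Q\to\AA^n-0$ with $w_i\in\{\xi_i,v_i\}$. Fix $i$. Collapsing the complement of the $i$-th axis identifies the reduced suspension spectrum of $\AA^n-0$ with that of $\GG\wedge(\AA^1/\GG)^{\wedge(n-1)}$. Under this identification, $w$ is given by the unit $w_i$ on the subscheme $\{w_l=0,\ l\neq i\}$ of $Q$, which is cut out transversally. On this subscheme $\xi_iv_i=1$. So replacing $\xi_i$ by $v_i$ multiplies the class of $w$ by the inversion of $\GG$, which is $\epsilon=-\langle-1\rangle$. The degree is thus $\epsilon^n$, and $\langle-1\rangle^n\epsilon^n=(-1)^n$.
\end{proof}

\begin{num}
Let $f:X\to X'$ be proper. Inverse image along $df$ in \eqref{eq:corr}, followed by direct image along $f'$ and by the trace $f_*K_X\to K_{X'}$, defines
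$$
f_!:H^0_C(T^*X,K_X)\longrightarrow H^0_{f_\circ C}(T^*X',K_{X'}).
$$
By Proposition \ref{prop:SS}(2), $f_*E$ is micro-supported on $f_\circ C$.
\end{num}

\begin{thm}\label{thm:push}
For every proper morphism $f:X\to X'$, one has $\CC(f_*E)=f_!\CC(E)$ in $H^0_{f_\circ C}(T^*X',K_{X'})$.
\end{thm}
\begin{proof}
Let $(B,b,N,F)$ be a test function on $X'$. Put $B_1=B\times_{X'}X$, with projection $f_B$ to $B$. Let $N_1$ be the inverse image of $N$ in $B_1\times X$, and let $\psi:N_1\to N$ be the induced proper morphism. Then $F_1=F\psi$ is a test function on $X$, and $dF_1=df\circ dF$. In particular $f_B(\Sigma_{F_1})=\Sigma_F$, where $\Sigma_F$ is defined using $f_\circ C$.

By (LA6), proper base change and the projection formula, $\cK_{f_*E,F}=\psi_*\cK_{E,F_1}$. Since $\psi\delta_1=\delta f_B$, the counit $\delta_{1*}\delta_1^!\to\mathrm{id}$ induces a map
$$
f_{B*}\delta_1^!\cK_{E,F_1}\longrightarrow\delta^!\cK_{f_*E,F}.
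$$
Its source and target are supported on $\Sigma_F$, by Lemma \ref{lm:vanish}. By (LA6), it is a map under $\un_B$ and over $b^*K_{X'}$, the source being equipped with
$$
\un_B\to f_{B*}\un\to f_{B*}\delta_1^!\cK_{E,F_1}\to f_{B*}(K_X)_{B_1}\to b^*K_{X'} .
$$
By \ref{num:supports}, $c_F(f_*E)$ is the direct image of $c_{F_1}(E)=dF_1^*\CC(E)$. By base change, this direct image is $dF^*f_!\CC(E)$. The uniqueness in Theorem \ref{thm:CC} concludes the proof.
\end{proof}

\begin{cor}\label{cor:index}
\begin{enumerate}
\item (Index formula.) If $a:X\to S$ is projective, then $a_*E$ is dualizable, and
$$
\chi(a_*E)=a_*\big(\omega^*\CC(E)\big)\quad\text{in }\End(\un_S)
$$
for every $1$-form $\omega$ on $X$, in particular for $\omega=0$.
\item (Conductor formula.) Let $f:X\to X'$ be a proper morphism to a smooth relative curve with \'etale coordinate $t$, and let $Z=d(tf)^{-1}(C)$. Then
$$
dt^*\CC(f_*E)=f_*\big(d(tf)^*\CC(E)\big)\quad\text{in }H^0_{f(Z)}(X',K_{X'}).
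$$
\end{enumerate}
\end{cor}
\begin{proof}
For $X'=S$, the characteristic cycle is the Euler characteristic. So (1) for $\omega=0$ is Theorem \ref{thm:push}, and any two $1$-forms are homotopic. For (2), pull back Theorem \ref{thm:push} along $dt$.
\end{proof}

\section{Quadratic multiplicities}

We are now in the geometric case. The scheme $X$ is smooth and quasi-projective of dimension $n$ over $k$, and $E$ is constructible.

\begin{num}\label{num:CW}
By Morel's theorem \cite{Mor12}, the zeroth homotopy module of the sphere is Milnor--Witt K-theory. The map from the sphere to this homotopy module sends $\CC(E)$ to a class
$$
\tCC(E)\in\tCH{}^n_{\Sing(E)}(T^*X,\det T_X)[1/p].
$$
By Theorem \ref{thm:holonomic}, $\Sing(E)$ has codimension at least $n$. The Rost--Schmid complex therefore identifies this group with a group of \emph{cycles}. Its elements are the sums $\sum m_a[C_a]$ over the $n$-dimensional components of $\Sing(E)$, where $m_a$ lies in the suitably twisted group $\GW(k(C_a))[1/p]$, and whose residues add up to zero along each subvariety of dimension $n-1$.

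All the results of Section 3 hold for $\tCC$. In particular Corollary \ref{cor:index}(1) is the quadratic index formula of the introduction. If $E$ is dualizable, Proposition \ref{prop:basic} gives
$$
\tCC(E)=(-1)^n\chi(E)\,[T^*_XX].
$$
If the set $Z$ of Corollary \ref{cor:index}(2) is finite, the conductor formula expresses the multiplicity of a cotangent fibre in $\tCC(f_*E)$, evaluated at $dt$, as a sum of local terms. For $E=\un$, these are $(-1)^n$ times the localized Euler classes of $d(tf)$. For instance, the map $t=x^2$ gives $-\langle2\rangle$ when $p\neq2$.
\end{num}

\begin{num}\label{num:JY}
Let $Z\subset X$ be closed of codimension at least $2$, and assume that $E$ is dualizable on $X-Z$. We recall the construction of \cite[\S\S3--4]{JY22}. Let $\mathbf H$ be the Milnor--Witt motivic cohomology spectrum with $p$ inverted, and put $K=K_X\otimes\mathbf H$. One has $H^0_Z(X,\mathbf H)=H^1_Z(X,\mathbf H)=0$. So $\chi(E_{X-Z})$ extends uniquely to a class $\mathrm{rk}(E)\in H^0(X,\mathbf H)$.

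For $A\in\SH(X\times X)$, let $\Phi(A)$ be the cofibre of $\Delta^*A\otimes\Delta^!\un\to\Delta^!A$. The object $\Phi(\cK_E)$ is supported on $Z$. So the maps $\un\to\Phi(\cK_E)\to\Phi(\Delta_*K)$ define a class $\beta\in H^0_Z(X,\Phi(\Delta_*K))$. The \emph{localized characteristic class} $C_X^Z(E)\in H^0_Z(X,K)$ is the unique lift of $\beta$ along $K\to\Phi(\Delta_*K)$.

Jin and Yang prove the following formula when $2$ is inverted or $n$ is odd, and conjecture it in general \cite[\S1.2, \S5]{JY22}.
\end{num}

\begin{cor}\label{cor:GOS}
In $H^0(X,K)$, one has $C_X(E)=\mathrm{rk}(E)\cdot C_X(\un_X)+C_X^Z(E)$.
\end{cor}
\begin{proof}
We take all classes with coefficients in $\mathbf H$. By Proposition \ref{prop:basic}, the class $\CC(E)-\mathrm{rk}(E)\CC(\un)$ vanishes over $X-Z$. So it lifts to a class $c$ with support in $(\Sing(E)\cup T^*_XX)\cap\pi^{-1}(Z)$. After restriction to the zero section, it suffices to show that $c=\pi^*C_X^Z(E)$ in $H^0_{\pi^{-1}Z}(T^*X,K)$.

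Let $\dot T^*X$ be the complement of the zero section. By Proposition \ref{prop:basic}(4), the kernel of restriction to $H^0_{\pi^{-1}Z}(\dot T^*X,K)$ is a quotient of $H^0_Z(X,\mathbf H)=0$. On $\dot T^*X$ the class $c$ agrees with $\CC(E)$. It thus suffices to prove that $\CC(E)$ and $\pi^*C_X^Z(E)$ agree there.

Let $(B,b,N,F)$ be the restriction to $\dot T^*X$ of the test function $F_0$ from the proof of Theorem \ref{thm:CC}. Lemma \ref{lm:vanish} for the unit object gives $\delta^!F^*\cJ=0$. The natural composite
$$
\Delta^*A\otimes\Delta^!\un\longrightarrow\Delta^!A\longrightarrow b_*\delta^!(A_N\otimes F^*\cJ)
$$
factors through $b_*(\delta^*A_N\otimes\delta^!F^*\cJ)=0$. We get a natural transformation $\Phi(A)\to b_*\delta^!(A_N\otimes F^*\cJ)$.

For $A=\Delta_*K$, composing with $r$ gives a map $\theta:\Phi(\Delta_*K)\to b_*b^*K$ extending the unit $K\to b_*b^*K$. Hence $\theta(\beta)=b^*C_X^Z(E)$. For $A=\cK_E$, we get a map $\Phi(\cK_E)\to b_*\delta^!\cK_{E,F}$ between objects supported on $Z$, under $\un$ and over $b_*b^*K$. By \ref{num:supports}, $\theta(\beta)=c_F(E)$. Since $dF:B\to\dot T^*X$ is a composite of affine bundles, this proves the claim.
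\end{proof}

\begin{num}\label{num:saito}
Let $\ell\neq p$ be a prime and let $\rho:\SH(X)^c\to D^b_c(X_{\bar k},\ZZ_\ell)$ be the $\ell$-adic realization \cite{Ayo14, CD16}. It is monoidal and commutes with $f^*$ and $f_!$.

Let $\mathcal O$ be the ring of integers of a finite extension of $\QQ_\ell$. For $\cF\in D^b_c(X_{\bar k},\mathcal O)$, write $\CC^{\mathrm S}(\cF)$ for Saito's cycle of the derived reduction of $\cF$ modulo the maximal ideal. We use the following facts from \cite[\S5]{Sai17}. The cycle $\CC^{\mathrm S}$ is additive, and commutes with \'etale inverse images and with closed immersions. The zero section has coefficient $(-1)^n$ times the generic rank. On a curve, the coefficient of $T^*_yX$ is minus the Artin conductor at $y$. Finally, at an isolated characteristic point $x$ of a function $f$, one has the Milnor formula
$$
(\CC^{\mathrm S}(\cF),df)_x=-\dim\mathrm{tot}\,\phi_x(\cF,f).
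$$
\end{num}

\begin{thm}\label{thm:saito}
The cycle $\sum_a\mathrm{rk}(m_a)[C_a]$, base changed to $\bar k$, is $\CC^{\mathrm S}(\rho E)$.
\end{thm}
\begin{proof}
For \'etale complexes of finite Tor-dimension over $\mathcal O/\ell^s$, acyclicity is the usual universal local acyclicity \cite{LZ22}. By Theorem \ref{thm:SS}, all the $\cF/\ell^s$ are micro-supported on Beilinson's singular support of the reduction of $\cF$, which has dimension $n$. Section 3, applied to these complexes, yields a cycle $cc(\cF)$ with coefficients in $\mathcal O$.

The functor $\rho$ preserves $\cJ$, acyclic objects, and the maps of \ref{num:kernel}. Applying \ref{num:supports} to $\rho\delta^!\to\delta^!\rho$, we see that $cc(\rho E)$ is the cycle in the statement. We may now assume $k=\bar k$. By Proposition \ref{prop:basic}, $cc$ and $\CC^{\mathrm S}$ have the same coefficient along the zero section.

\smallskip\noindent
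\emph{Curves.} Let $X$ be a curve, and let $d_y(\cF)\in\mathcal O$ be the coefficient of $T^*_yX$ in $cc(\cF)-\CC^{\mathrm S}(\cF)$. It is additive, and vanishes for skyscrapers and for lisse sheaves. Modulo $\ell^s$, it depends only on the restriction of $\cF/\ell^s$ to an \'etale neighbourhood of $y$. If $X$ is projective, the index formula and the Grothendieck--Ogg--Shafarevich formula give
\begin{equation}\label{eq:sum}
\textstyle\sum_yd_y(\cF)=0 .
\end{equation}

By \ref{num:generators} and Grothendieck's monodromy theorem, $\rho E$ has quasi-unipotent local monodromy. A quasi-unipotent lattice is filtered by saturated sublattices with graded pieces of finite monodromy. Modulo $\ell^s$, this filtration extends to a punctured \'etale neighbourhood. A torsion representation is a quotient of two lattices of finite monodromy. So it suffices to show that $d$ vanishes on lattices with finite local monodromy, and we may enlarge $\mathcal O$.

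On tame characters of finite order, $d$ is a well-defined function with $d(1)=0$. Applying \eqref{eq:sum} to Kummer sheaves on $\PP^1-\{0,1,\infty\}$ gives
$$
d(\chi)+d(\chi')+d((\chi\chi')^{-1})=0 .
$$
So $d$ is a homomorphism from a torsion group to a torsion-free group, and it vanishes. Hence $d$ vanishes on tame representations with finite image. By the Katz--Gabber theorem \cite[Thm.~1.4.1]{Kat86}, every representation with finite image is the monodromy at $0$ of a lisse sheaf on $\GG$ which has finite monodromy and is tame at $\infty$. So \eqref{eq:sum} gives $d=0$.

\smallskip\noindent
\emph{General case.} Both cycles commute with closed immersions and with restriction to open subsets. Extending $E$ by zero, we may thus assume $X=\PP^n$. Put $\cF=\rho E$, and let $C$ be the union of its singular support and of the zero section. Let $C_a$ be a component other than the zero section. Choose a closed point $(x,\xi)\in C_a$ which lies on no other component.

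Call $x'$ a \emph{bad point} of a cubic form $G$ if $G(x')=0$ and $dG(x')\in C$. Each point of $\PP(C)$, a scheme of dimension $n-1$, imposes $n$ conditions on $G$. Being singular at a given point imposes $n+1$ conditions. So a general cubic has no bad point. Since cubics separate $1$-jets at two points, the same count shows that a general cubic $G$ through $x$ with $dG(x)\in k\xi$ is smooth, and has $x$ as its only bad point. Fix such a $G$, and a cubic $G'$ without bad points such that $G'(x)\neq0$.

Let $Y\subset\AA^1$ be a neighbourhood of $0$ such that $G-tG'$ has no bad point for $t\in Y-0$. Put $X_1=\{G=tG'\}\subset X\times Y$, with projections $h:X_1\to X$ and $f:X_1\to Y$. Then $f$ is smooth and projective, and $h$ is an open immersion near $(x,0)$. At every other point, the restriction of $h$ to the fibre of $f$ is non-characteristic. Hence $h$ is non-characteristic, and $df$ meets $h^\circ C$ only at $(x,0)$.

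Put $\mathcal G=Rf_*h^*\cF$. By Proposition \ref{prop:SS}(3), Proposition \ref{prop:basic}(2) and Corollary \ref{cor:index}(2), the coefficient of $T_0^*Y$ in $cc(\mathcal G)$ is $(cc(\cF),df)_x$. By the Milnor formula and the triangle of vanishing cycles, its coefficient in $\CC^{\mathrm S}(\mathcal G)$ is $(\CC^{\mathrm S}(\cF),df)_x$. These coefficients are equal by the case of curves, as $\mathcal G$ is the realization of a constructible object. At $x$, the section $df$ meets only the component $C_a$, and does so with positive multiplicity. So $C_a$ has the same coefficient in $cc(\cF)$ and in $\CC^{\mathrm S}(\cF)$.
\end{proof}

\end{document}
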